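\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\title[Normal coverings with intermediate bottoms of spectra]
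{Normal coverings with intermediate bottoms of spectra and intermediate critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every connected Riemannian surface $M$, of any topological type, the
bottoms of the spectra of the normal coverings of $M$ fill the whole interval
$[\lambda_0(M),\lambda_0(\tM)]$. The same holds for geometrically finite
hyperbolic $3$-manifolds and for closed manifolds with virtually special
fundamental group. For a non-elementary convex cocompact Kleinian group of
critical exponent $\delta$, the critical exponents of the infinite normal
subgroups are exactly the numbers in $(\delta/2,\delta]$.
\end{abstract}

\maketitle

\section{Introduction}

How the spectrum of the Laplacian reacts to a covering is a classical question.
Let $M$ be a connected Riemannian manifold without boundary, not necessarily
complete, with fundamental group $\Gamma$ and universal covering $\tM$. The
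\emph{bottom of the spectrum} of $M$ is
$$\lambda_0(M):=\inf\left\{\frac{\int|\nabla f|^2}{\int f^2}:
0\ne f\in C_c^\infty(M)\right\}.$$
For a normal subgroup $N$ of $\Gamma$ put $M_N:=N\backslash\tM$. Then
$\lambda_0(M)\le\lambda_0(M_N)\le\lambda_0(\tM)$. For closed $M$, Brooks
\cite{Br81,Br85} proved that the first inequality is an equality exactly when
$\Gamma/N$ is amenable. If $\tM=\HH^{d+1}$, then $\lambda_0(M_N)$ is a function
of the \emph{critical exponent}
$$\delta(N):=\limsup_{R\to\infty}\frac1R\ln
\bigl|\{\gamma\in N:d(o,\gamma o)\le R\}\bigr|.$$
It equals $\delta(N)(d-\delta(N))$ if $\delta(N)\ge d/2$, and $d^2/4$ otherwise
\cite{Sul}. These results leave the following realization problem.

\begin{problem}
Which numbers belong to the set
$$\cL(M):=\bigl\{\lambda_0(M_N):N\text{ is a normal subgroup of }\Gamma\bigr\}?$$
Is it the whole interval $[\lambda_0(M),\frac14]$ when $M$ is a hyperbolic
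surface? Which numbers are critical exponents of normal subgroups of a given
Kleinian group?
\end{problem}

Earlier work concerns mostly the two ends of the range. Brooks' criterion was
extended in \cite{BMP,CDS,DS}, among many other papers. At the other end, Falk
and Stratmann \cite{FS} proved that $\delta(N)\ge\delta(\Gamma)/2$ for every
infinite normal subgroup of a non-elementary Kleinian group. Jaerisch \cite{Jae}
showed that the inequality is strict for groups of divergence type, and this was
generalized in \cite{AC,MYJ}. Bonfert-Taylor, Matsuzaki and Taylor \cite{BMT}
showed that the bound is sharp for closed hyperbolic surfaces.

Intermediate values are better understood when normality is dropped. See Coulon,
Louvaris, Wise and Yehuda \cite{CLWY} for arbitrary subgroups of free groups and
surface groups, and Magee \cite{Mag} for the first eigenvalue of arithmetic
surfaces. A normal covering is harder to adjust, because every local change is
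repeated over the whole deck group. For the related spectral radius of a Cayley
graph, Kassabov and Pak \cite{KP} obtained continuum many values. See also Tamuz
and Zheng \cite{TZ}. We know of no published result showing that $\cL(M)$
contains an interval for some hyperbolic surface $M$.

Here we solve the problem for all surfaces and for a large class of manifolds of
higher dimension. The surfaces may have infinitely generated fundamental group,
unbounded geometry and essential spectrum reaching down to $0$. To handle this
we work with convolution operators whose coefficients are themselves operators,
and we work below a prescribed normal subgroup.

We call a countable group \emph{virtually special} if a subgroup of finite index
embeds in a finitely generated right-angled Artin group. For a normal subgroup
$P$ of a countable group $\Gamma$, let $\cN(P)$ be the set of normal subgroups of
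$\Gamma$ contained in $P$. It is a compact subset of $\{0,1\}^\Gamma$. The
trivial subgroup is denoted by $1$.

\begin{definition}\label{defspec}
Let $\Gamma$ be a countable group and $P$ be a normal subgroup.
\begin{enumerate}
\item A \emph{positive element} over $\Gamma$ is a family
$T=(T_\gamma)_{\gamma\in\Gamma}$ of bounded operators on a real space
$L^2(\Omega)$ such that $\supp T:=\{\gamma:T_\gamma\ne0\}$ is finite,
$T_\gamma^*=T_{\gamma^{-1}}$, and each $T_\gamma$ maps nonnegative functions to
nonnegative functions.
\item For a normal subgroup $N$, we write $\|T\|_N$ for the norm of the operator
on $\ell^2(\Gamma/N;L^2(\Omega))$ that sends $\xi$ to
$x\mapsto\sum_\gamma T_\gamma\xi(x\gamma)$.
\item A function $\Theta:\cN(P)\to\RR$ is \emph{spectral} if it is a uniform
limit of functions $N\mapsto g(\|T\|_N)$, where $T$ is a positive element and
$g:[0,\infty)\to\RR$ is continuous and nondecreasing.
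\end{enumerate}
\end{definition}

All our geometric results rest on the next theorem.

\begin{theorem}\label{thkey}
Let $\Gamma$ be virtually special, $P$ be a normal subgroup and $\Theta$ be a
spectral function on $\cN(P)$. For every
$\alpha\in\bigl(\Theta(1),\Theta(P)\bigr]$ there is a Cantor set
$\cK\subset\cN(P)$ such that $1\in\cK$ and $\{N\in\cK:\Theta(N)=\alpha\}$ is
residual in $\cK$.
\end{theorem}

Put $\lambda_\infty(M):=\sup\{\lambda_0(M\setminus K):K\text{ is compact}\}$,
where $\lambda_0(\emptyset):=\infty$. For complete $M$ this is the bottom of the
essential spectrum \cite{DL}. Our main results are the following two theorems.

\begin{theorem}\label{thmain}
Let $M$ be a connected Riemannian manifold that satisfies one of these
conditions:
\begin{enumerate}
\item\label{itsurf} $\dim M=2$;
\item\label{itspec} $\pi_1(M)$ is virtually special and
$\lambda_\infty(M)\ge\lambda_0(\tM)$.
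\end{enumerate}
Then
$$\cL(M)=\bigl[\lambda_0(M),\lambda_0(\tM)\bigr].$$
Moreover, for every interior point $\lambda$ of this interval and every finite
set $D\subset\pi_1(M)\setminus\{1\}$, there are continuum many normal subgroups
$N$ with $N\cap D=\emptyset$ and $\lambda_0(M_N)=\lambda$.
\end{theorem}

The inequality in \eqref{itspec} is automatic for closed manifolds. Critical
exponents below $d/2$ are invisible to $\lambda_0$, but they can be prescribed
as well.

\begin{theorem}\label{thexp}
Let $\Gamma$ be a virtually special group, not virtually cyclic, that acts
properly and cocompactly by isometries on a proper geodesic Gromov hyperbolic
space. Then
$$\bigl\{\delta(N):N\text{ is an infinite normal subgroup of }\Gamma\bigr\}
=\bigl(\delta(\Gamma)/2,\ \delta(\Gamma)\bigr].$$
\end{theorem}

The hypothesis on the group is known in the cases of classical interest.

\begin{proposition}[{\cite{Agol,HW,Wise}; see also \cite{AFW}}]\label{prlist}
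Free groups of finite or countable rank, fundamental groups of closed surfaces
and finitely generated discrete groups of isometries of $\HH^3$ are virtually
special.
\end{proposition}

Geometrically finite hyperbolic $3$-manifolds satisfy $\lambda_\infty\ge1$
\cite{LP}. A convex cocompact group acts cocompactly on the convex hull of its
limit set. The critical exponent of a non-elementary Kleinian group is the
Hausdorff dimension of its conical limit set \cite{BJ}. Hence we obtain:

\begin{corollary}\label{corhyp}
The following hold.
\begin{enumerate}
\item If $M$ is a complete hyperbolic surface, then
$\cL(M)=[\lambda_0(M),\frac14]$.
\item If $M$ is a geometrically finite hyperbolic $3$-manifold, then
$\cL(M)=[\lambda_0(M),1]$.
\item Let $\Gamma$ be a non-elementary convex cocompact group of isometries of
$\HH^3$ whose limit set has Hausdorff dimension $\delta$. Then the Hausdorff
dimensions of the conical limit sets of its infinite normal subgroups are
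exactly the numbers in $(\delta/2,\delta]$.
\end{enumerate}
\end{corollary}

Some hypothesis on the group is necessary, by Example \ref{exT}. We do not treat
hyperbolic $3$-manifolds with degenerate ends, nor convex cocompact groups in
higher dimensions that are not known to be virtually special.

The idea of the proof is as follows. Intersecting $N$ with the kernel of an
almost amenable quotient barely lowers $\|T\|_N$. We construct finitely many
almost amenable quotients which together lower it almost as far as possible.
Adding them one at a time, we pass close to every intermediate value. A category
argument then yields the exact values.

Several ingredients have antecedents. Diagonal products of quotients are used in
\cite{KP,TZ}, permutational wreath products over line-like graphs in \cite{BE},
and almost invariant vectors in regular representations of nonamenable groups in
\cite{Osin}. Our tame homomorphisms are a relative form of the cancellation
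argument of Haagerup \cite{Haa} and of the centroid property of Sapir
\cite{Sap}. Louder and Magee \cite{LM} also control norms in quotients by
applying a subexponential bound to high powers. Lemma \ref{lemBS} is the
argument of Broder and Shamir \cite{BS}. A reduction of the Laplacian on a
noncompact surface to finitely many operator coefficients appears in Hide and
Magee \cite{HM}. The passage from two-sided approximation and semicontinuity to
a residual level set is the one used for entropy by Sun \cite[Section 5]{Sun}.
See also \cite{FT}.

Section \ref{secpre} fixes notation. Section \ref{seccomp} contains two
comparison lemmas, and Section \ref{secconstr} contains the main construction.
Theorem \ref{thkey} is proved in Section \ref{secint}, and Theorems \ref{thmain}
and \ref{thexp} in Section \ref{secgeo}. Section \ref{secex} gives examples.

\section{Preliminaries}\label{secpre}

All groups are countable and all Hilbert spaces are real. The right regular
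representation of a group $G$ is $(\rho(g)\eta)(x):=\eta(xg)$, and
$\one_g\in\ell^2(G)$ is the indicator function of $g$.

\subsection{Positive elements}
For a positive element $T$ over $\Gamma$ and a homomorphism $\psi:\Gamma\to G$,
define a self-adjoint operator on $\ell^2(G;L^2(\Omega))$ by
$$(T^\psi\xi)(x):=\sum_\gamma T_\gamma\,\xi\bigl(x\psi(\gamma)\bigr).$$
Splitting $G$ into left cosets of $\psi(\Gamma)$, we see that
$\|T^\psi\|=\|T\|_{\ker\psi}\le\sum_\gamma\|T_\gamma\|$. Since
$|\langle T^\psi\xi,\xi\rangle|\le\langle T^\psi|\xi|,|\xi|\rangle$, we have
\begin{equation}\label{eqvar}
\|T^\psi\|=\sup\bigl\{\langle T^\psi\xi,\xi\rangle:
\xi\ge0,\ \|\xi\|=1,\ \xi\text{ has finite support in }G\bigr\}.
\end{equation}
The convolution power $T^m$ is again a positive element, and
$(T^m)^\psi=(T^\psi)^m$. Hence
\begin{equation}\label{eqpow}
\|T^m\|_N=\|T\|_N^m.
\end{equation}

\begin{lemma}\label{lemlsc}
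Every spectral function is lower semicontinuous.
\end{lemma}

\begin{proof}
It suffices to treat $N\mapsto\|T\|_N$. Let $\xi$ be a finitely supported
function on $\Gamma/N$ and let $D\subset\Gamma$ be a set of representatives of
its support. Suppose that $N'$ and $N$ have the same intersection with the finite
set $D^{-1}D(\supp T\cup\{1\})$. Define $\xi'(dN'):=\xi(dN)$ for $d\in D$, and
$\xi':=0$ elsewhere on $\Gamma/N'$. Then $\xi'$ has the same norm as $\xi$ and
gives the same value in \eqref{eqvar}.
\end{proof}

\subsection{Wreath products}\label{subwr}
Permutations act on the right. For a finite set $X$, the group $G\wr\Sym(X)$
consists of the products $\sigma h$ with $\sigma\in\Sym(X)$ and $h\in G^X$. They
are multiplied by the rule
$$(\sigma h)(\tau k)=\sigma\tau\,h^\tau k,\qquad h^\tau(y):=h(y\tau^{-1}).$$
We call $x[y]:=h(y)$ the \emph{lamp} of $x=\sigma h$ at $y$. When $n$ is
understood, we write $\widehat G:=G\wr\Sym(n)$. A homomorphism $\phi:G\to Q$
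induces $\widehat\phi:\widehat G\to\widehat Q$. For $B\subset G$, let
$\widehat B$ be the set of elements of $\widehat G$ with all lamps in $B$, and
let $B^m$ be the set of products of $m$ elements of $B$. Then
$(\widehat B)^m\subset\widehat{B^m}$. Recall that a group containing $G$ with
index $n$ embeds in $G\wr\Sym(n)$.

Let
$$W:=\langle a,b,c\mid a^2=b^2=c^2=1\rangle,\qquad \Sigma:=\{a,b,c\},$$
and let $B_L$ be the ball of radius $L$ in $W$. A word in $\Sigma$ is reduced if
consecutive letters differ. The group $W$ contains all countable free groups.

Let $\cC$ be the class of groups that embed in $W\wr\Sym(n)$ for some $n$. It
contains all finite groups and all countable free groups. It is closed under
subgroups, finite direct products and the operation $G\mapsto G\wr\Sym(n)$, and
so under passing to overgroups of finite index. Its members are residually
finite. Put
$$\cW:=\{N\in\cN(\Gamma):\Gamma/N\in\cC\},\qquad
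\cW_P:=\{P\cap N:N\in\cW\}.$$
Both families are closed under finite intersections.

\subsection{Coverings and heat kernels}\label{subheat}
If $U'\to U$ is a Riemannian covering of possibly disconnected manifolds, then
\begin{equation}\label{eqmono}
\lambda_0(U')\ge\lambda_0(U).
\end{equation}
Indeed, for $f\in C_c^\infty(U')$ the function
$y\mapsto\bigl(\sum_{y'\mapsto y}f(y')^2\bigr)^{1/2}$ is Lipschitz, has compact
support and has no larger Rayleigh quotient (cf. \cite{BMP}).

We write $\Delta$ for the Friedrichs extension of the nonnegative Laplacian. Let
$0\le V\in C_c^\infty(M)$, and use the same letter for the lifts of $V$. On each
covering of $M$ the semigroup $e^{-t(\Delta+V)}$ has a nonnegative symmetric
kernel, which is smooth for $t>0$ (see \cite{Gri} for background). If $k_t$ is
the kernel on $\tM$, then the kernel on $M_N$ is
\begin{equation}\label{eqheat}
\sum_{\gamma\in N}k_t(w,\gamma w').
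\end{equation}
This follows from the Feynman--Kac formula, since Brownian motion on $\tM$
projects to Brownian motion on $M_N$ with the same lifetime.

\section{Small Sets and Tame Homomorphisms}\label{seccomp}

The two notions below give lower and upper bounds, respectively, for the norms
$\|T\|_N$.

\begin{definition}\label{deftame}
Let $B$ be a subset of a group $G$.
\begin{enumerate}
\item The set $B$ is \emph{$\ep$-small} if there is a unit vector
$\eta\in\ell^2(G)$ with $\|\rho(g)\eta-\eta\|\le\ep$ for every $g\in B$.
\item A homomorphism $\phi:G\to Q$ is \emph{$(B,K)$-tame} if there are sets
$O(x)\subset G$, $x\in Q$, each with at most $K$ elements, such that
$$O(x)\cap u\,O\bigl(x\phi(u)\bigr)\ne\emptyset
\quad\text{for every $x\in Q$ and every $u\in B$}.$$
\end{enumerate}
\end{definition}

The identity of $G$ is $(G,1)$-tame, with $O(x)=\{x^{-1}\}$. If $\phi_i$ is
$(B^{(i)},K_i)$-tame for $i=1,2$, then $\phi_1\times\phi_2$ is
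$(B^{(1)}\times B^{(2)},K_1K_2)$-tame.

\begin{lemma}\label{lemwr}
If $B$ is $\ep$-small in $G$, then $\widehat B$ is $n\ep$-small in
$G\wr\Sym(n)$. If $\phi$ is $(B,K)$-tame, then $\widehat\phi$ is
$(\widehat B,K^n)$-tame.
\end{lemma}

\begin{proof}
Let $u=\tau v\in\widehat B$. The unit vector
$\sigma h\mapsto(n!)^{-1/2}\prod_i\eta(h(i))$ is fixed by $\rho(\tau)$, and it is
moved at most $n\ep$ by $\rho(v)$. This proves the first claim.

For the second, put $O_n(h):=\prod_iO(h(i))$ and
$\widehat O(\sigma h):=O_n(h)\sigma^{-1}$. If $x=\sigma h$, then
$x\widehat\phi(u)=\sigma\tau\,h^\tau\phi(v)$. Therefore
$$\widehat O(x)=\tau\,O_n(h^\tau)\,\tau^{-1}\sigma^{-1},\qquad
u\,\widehat O\bigl(x\widehat\phi(u)\bigr)
=\tau\,v\,O_n\bigl(h^\tau\phi(v)\bigr)\,\tau^{-1}\sigma^{-1}.$$
These sets meet, by the tameness of $\phi$ in each coordinate.
\end{proof}

\begin{lemma}\label{lemsmall}
Let $\chi:\Gamma\to E$ be a homomorphism such that $\chi(\supp T)$ is
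$\ep$-small. Then for every normal subgroup $N$ we have
$$\|T\|_{N\cap\ker\chi}\ge(1-\ep)\|T\|_N.$$
\end{lemma}

\begin{proof}
Let $\psi:\Gamma\to\Gamma/N$ be the projection, $\xi$ be as in \eqref{eqvar} and
$\eta$ be as in Definition \ref{deftame}. Then
$$\bigl\langle T^{(\psi,\chi)}(\xi\otimes\eta),\xi\otimes\eta\bigr\rangle
=\sum_\gamma\bigl\langle\rho(\chi(\gamma))\eta,\eta\bigr\rangle
\sum_x\bigl\langle T_\gamma\xi(x\gamma),\xi(x)\bigr\rangle.$$
The inner sums are nonnegative, and their coefficients are at least $1-\ep$ for
$\gamma\in\supp T$.
\end{proof}

\begin{lemma}\label{lemtame}
Let $\psi:\Gamma\to G$ satisfy $\psi(\supp T)\subset B$ and let $\phi:G\to Q$ be
$(B,K)$-tame. Then $\|T^{\phi\psi}\|\le K\|T^\psi\|$.
\end{lemma}

\begin{proof}
Let $\xi\ge0$ be a unit vector in $\ell^2(Q;L^2(\Omega))$. For $y\in Q$ define a
function $\xi_y$ on $G$ by
$$\xi_y(g):=\begin{cases}
\xi(y\phi(g)),&\text{if }g^{-1}\in O(y\phi(g));\\
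0,&\text{otherwise}.\end{cases}$$
Then $\sum_y\|\xi_y\|^2=\sum_x|O(x)|\,\|\xi(x)\|^2\le K$.

Given $x\in Q$ and $\gamma\in\supp T$, put $u:=\psi(\gamma)$ and choose
$p\in O(x)\cap uO(x\phi(u))$. For $y:=x\phi(p)$ and $g:=p^{-1}$ we have
$$\xi_y(g)=\xi(x)\quad\text{and}\quad\xi_y(gu)=\xi(x\phi(u)).$$
The map $(x,\gamma)\mapsto(y,g,\gamma)$ is injective, because $x=y\phi(g)$. As
all terms are nonnegative, we get
$$\langle T^{\phi\psi}\xi,\xi\rangle
\le\sum_y\langle T^\psi\xi_y,\xi_y\rangle\le K\|T^\psi\|.\qedhere$$
\end{proof}

\begin{corollary}\label{corpow}
Let $\psi:\Gamma\to G\wr\Sym(n)$ satisfy $\psi(\supp T)\subset\widehat B$ and let
$\phi:G\to Q$ be $(B^m,K)$-tame. Then for every normal subgroup $P$ we have
$$\|T\|_{P\cap\ker\widehat\phi\psi}\le K^{n/m}\,\|T\|_{P\cap\ker\psi}.$$
\end{corollary}

\begin{proof}
By Lemma \ref{lemwr}, the product of the identity of $\Gamma/P$ with
$\widehat\phi$ is $(\Gamma/P\times\widehat{B^m},K^n)$-tame. Apply Lemma
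\ref{lemtame} to $T^m$ and the homomorphism
$\gamma\mapsto(\gamma P,\psi(\gamma))$, and use \eqref{eqpow}.
\end{proof}

\section{Tame Products of Almost Amenable Quotients}\label{secconstr}

This section proves the proposition on which the whole argument depends.

\begin{proposition}\label{prmain}
For every $\ep\in(0,1)$ there is $C>0$ with the following property. For every
sufficiently large integer $L$ there are groups $Q_1,\dots,Q_k\in\cC$ and
homomorphisms $\phi_j:W\to Q_j$ such that
\begin{enumerate}
\item\label{itsmall} $\phi_j(\Sigma)$ is $\ep$-small for each $j$;
\item\label{ittame} $\phi:=(\phi_1,\dots,\phi_k):W\to Q:=\prod_jQ_j$ is
$(B_L,e^{C\sqrt L})$-tame.
\end{enumerate}
\end{proposition}

Each $\phi_j$ comes from a finite Schreier graph with some long thin handles.
The length of the handles gives \eqref{itsmall}. Averaging over all the graphs
gives \eqref{ittame}.

\subsection{Construction}
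Put
$$r:=\lfloor128\sqrt L\rfloor+1,\qquad \ell:=\lceil5r/\ep^2\rceil,$$
and let $Y$ be a set with $|Y|=64L^4$. We take $L$ so large that
\begin{equation}\label{eqlarge}
4L(2r+L)\le|Y|.
\end{equation}
Fix distinct points $e_1,\dots,e_r,e_1',\dots,e_r'\in Y$, which we call
\emph{marked}. Let $F$ be the free group on $g_1,\dots,g_r$.

Let $\omega$ be a triple of fixed point free involutions of $Y$, indexed by
$\Sigma$. It defines a right action of $W$ on $Y$, written $y\cdot u$. It also
defines a graph on $Y$ in which each vertex has one edge with each label in
$\Sigma$. Given a reduced word $z=z_1\cdots z_\ell$, we modify this graph in two
steps.
\begin{itemize}
\item For each $s$, delete the $z_1$-edge at $e_s$ and the $z_\ell$-edge at
$e_s'$.
\item For each $s$, add new vertices $v_{s,1},\dots,v_{s,\ell-1}$ and put
$v_{s,0}:=e_s$, $v_{s,\ell}:=e_s'$. Join $v_{s,i-1}$ to $v_{s,i}$ by an edge
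labelled $z_i$. We call this path the \emph{$s$-th handle}.
\end{itemize}
Let $X=X_{z,\omega}$ be the new vertex set. Each vertex has at most one edge
with each label. So we get a right action of $W$ on $X$, written $yu$: a letter
moves a vertex along the edge with that label, and fixes it if there is no such
edge.

Give the step from $e_s$ to $v_{s,1}$ the weight $g_s$, the reverse step the
weight $g_s^{-1}$, and every other step the weight $1$. Let $\kappa(y,u)\in F$
be the product of the weights along the path from $y$ labelled $u$. This is well
defined for $u\in W$, and $\kappa(y,uu')=\kappa(y,u)\kappa(yu,u')$. Hence there
is a homomorphism
$$\phi_{z,\omega}:W\to Q_{z,\omega}:=F\wr\Sym(X)$$
that sends $u$ to the element with permutation $y\mapsto yu$ and with lamp
$\kappa(y,u)$ at $yu$. For $x\in Q_{z,\omega}$ we have
\begin{equation}\label{eqlamp}
\bigl(x\,\phi_{z,\omega}(u)\bigr)[yu]=x[y]\,\kappa(y,u).
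\end{equation}
We let $\phi_1,\dots,\phi_k$ be the homomorphisms $\phi_{z,\omega}$ for all
pairs $(z,\omega)$.

\begin{lemma}\label{lemhandle}
Each set $\phi_{z,\omega}(\Sigma)$ is $\ep$-small.
\end{lemma}

\begin{proof}
Put $\theta:=\pi/(2\ell)$. Define unit vectors in $\ell^2(F)$ by
$\eta_y:=\one_1$ for $y\in Y$ and
$$\eta_{v_{s,i}}:=\cos(i\theta)\one_{g_s}+\sin(i\theta)\one_1
\quad\text{for }0<i<\ell.$$
Consider the unit vector
$\eta(x):=(|X|!)^{-1/2}\prod_{y\in X}\eta_y(x[y])$. For $t\in\Sigma$,
\eqref{eqlamp} gives
$$\bigl\langle\rho(\phi_{z,\omega}(t))\eta,\eta\bigr\rangle
=\prod_{y\in X}\bigl\langle\rho(\kappa(y,t))\eta_{yt},\eta_y\bigr\rangle.$$
A factor equals $\cos\theta$ if the step from $y$ to $yt$ runs along an edge of
a handle, and it equals $1$ otherwise. There are at most $2r\ell$ factors of the
first kind. So the product is at least $1-r\ell\theta^2$, and
$$\|\rho(\phi_{z,\omega}(t))\eta-\eta\|^2\le2r\ell\theta^2
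\le\frac{5r}{\ell}\le\ep^2.\qedhere$$
\end{proof}

\subsection{Tameness estimate}
We now choose $\omega$ and $s\in\{1,\dots,r\}$ uniformly and independently. When
we follow a path in the graph on $Y$, we reveal its edges one at a time. The far
end of a newly revealed edge is uniformly distributed on a set that contains all
unvisited vertices. For paths of length at most $2L$, this set has at least
$|Y|/2$ elements.

\begin{lemma}\label{lemBS}
For every $u\in B_{2L}\setminus\{1\}$ and every $y\in Y$, we have
$$\PP(y\cdot u=y)\le7\sqrt L/|Y|.$$
\end{lemma}

\begin{proof}
By symmetry the probability is the expected proportion of fixed points of $u$,
so it is invariant under conjugation. Single letters have no fixed points. Thus
we may assume that $u$ is a reduced word of length $m\le2L$ whose first and last
letters differ.

Follow the path from $y$ labelled $u$. Call a step a \emph{coincidence} if it
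reveals a new edge ending at a visited vertex. Given the past, a step is a
coincidence with probability at most $2m/|Y|$. So two or more coincidences occur
with probability at most $4m^4/|Y|^2\le1/|Y|$.

A closed path has at least one coincidence. If it has exactly one, then the
revealed graph is connected and has exactly one cycle. The path never
backtracks, even at its base point, so this graph has no vertex of degree one.
Hence it is a cycle, its length $d$ divides $m$, and step $d$ is a coincidence
ending at $y$. For given $d$ this has probability at most $2/|Y|$. Since $m$ has
at most $2\sqrt m$ divisors, the total probability is at most
$(4\sqrt{2L}+1)/|Y|$.
\end{proof}

For $x=(x_{z,\omega})\in Q$ and $p\in B_L$, put
\begin{align*}
\pi_z(x,p)&:=\PP\bigl(\text{the reduced word }
x_{z,\omega}[e_s\cdot p^{-1}]\text{ ends with }g_s^{-1}\bigr),\\
\pi_z'(x,p)&:=\PP\bigl(\text{the reduced word }
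x_{z,\omega}[e_s'\cdot p^{-1}]\text{ ends with }g_s\bigr).
\end{align*}
Note that these use the unmodified action on $Y$.

\begin{lemma}\label{lemdich}
Suppose that the concatenation $u=pzq^{-1}$ is a reduced word of length at most
$L$. Then for every $x\in Q$ we have
$$\pi_z(x,p)+\pi_z'\bigl(x\phi(u),q\bigr)\ge\tfrac12.$$
\end{lemma}

\begin{proof}
Consider the paths in $Y$ from $e_s$ labelled $p^{-1}$ and from $e_s'$ labelled
$q^{-1}$. Call $(\omega,s)$ \emph{clean} if neither path meets a marked point
after its start. As long as a reduced path visits distinct vertices, each step
reveals a new edge. That edge ends at a marked or visited vertex with
probability at most $2(2r+L)/|Y|$. The two paths have total length at most $L$.
By \eqref{eqlarge}, $(\omega,s)$ is clean with probability at least $\frac12$.

Let $(\omega,s)$ be clean. As $u$ is reduced, $p^{-1}$ does not begin with $z_1$
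and $q^{-1}$ does not begin with $z_\ell$. So no edge of the two paths is
deleted in $X_{z,\omega}$. Hence the path in $X_{z,\omega}$ from
$y:=e_s\cdot p^{-1}$ labelled $u$ runs to $e_s$, crosses the $s$-th handle and
ends at $y':=e_s'\cdot q^{-1}$. Its weight is $g_s$. By \eqref{eqlamp},
$$\bigl(x\phi(u)\bigr)_{z,\omega}[y']=x_{z,\omega}[y]\,g_s.$$
Either $x_{z,\omega}[y]$ ends with $g_s^{-1}$, or this product ends with $g_s$.
\end{proof}

\begin{lemma}\label{lemfew}
For every $x\in Q$ and every $z$, at most $|Y|$ elements $p\in B_L$ satisfy
$\pi_z(x,p)\ge\frac14$. The same holds for $\pi_z'$.
\end{lemma}

\begin{proof}
Let $A$ be the set of these $p$ and suppose that $|A|>|Y|$. For given $\omega$,
let $\nu_s$ be the distribution of $e_s\cdot p^{-1}$ for uniform $p\in A$. By
Lemma \ref{lemBS},
$$\EE\|\nu_s\|_2^2=\frac1{|A|^2}\sum_{p,p'\in A}
\PP\bigl(e_s\cdot p^{-1}p'=e_s\bigr)
\le\frac1{|A|}+\frac{7\sqrt L}{|Y|}\le\frac{8\sqrt L}{|Y|}.$$
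Let $Y_s$ be the set of $y\in Y$ such that $x_{z,\omega}[y]$ ends with
$g_s^{-1}$. The sets $Y_1,\dots,Y_r$ depend on $\omega$, but they are always
disjoint. So for each $\omega$ the Cauchy--Schwarz inequality gives
$$\sum_s\nu_s(Y_s)\le\sum_s|Y_s|^{1/2}\|\nu_s\|_2
\le\Bigl(|Y|\sum_s\|\nu_s\|_2^2\Bigr)^{1/2}.$$
By the definition of $A$, the left side has expectation at least $r/4$. By
Jensen's inequality, the right side has expectation at most
$(8r\sqrt L)^{1/2}$. Thus $r\le128\sqrt L$, contrary to the choice of $r$. The
proof for $\pi_z'$ is identical.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prmain}]
Conclusion \eqref{itsmall} is Lemma \ref{lemhandle}. For $x\in Q$, let $A(x)$
consist of $1$ and of all $p\in B_L$ such that $\pi_z(x,p)\ge\frac14$ or
$\pi_z'(x,p)\ge\frac14$ for some $z$. Put $O(x):=A(x)B_\ell$. By Lemma
\ref{lemfew} and the bound $|B_\ell|\le3\cdot2^\ell$,
$$|O(x)|\le\bigl(1+2|Y|\,|B_\ell|\bigr)|B_\ell|\le e^{C\sqrt L},$$
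where $C$ depends only on $\ep$.

Let $u=u_1\cdots u_m$ be reduced, with $m\le L$. Put $x':=x\phi(u)$,
$p_i:=u_1\cdots u_i$ and $q_i:=u^{-1}p_i$. We need an index $j$ with
$p_j\in O(x)$ and $q_j\in O(x')$. Let $i\ge0$ be the largest index with
$p_i\in A(x)$.

If $i+\ell\ge m$, then $j=m$ works, because $q_m=1$. Otherwise
$u=p_{i+1}\,z\,q_{i+1+\ell}^{-1}$ for a word $z$ of length $\ell$. Since
$p_{i+1}\notin A(x)$, Lemma \ref{lemdich} gives $q_{i+1+\ell}\in A(x')$. Then
$j=i+\ell$ works.
\end{proof}

\section{Intermediate Values}\label{secint}

\subsection{Virtually special groups}
We first approximate a virtually special group by quotients in $\cC$. Let a
group $A$ act on a set $S$. It acts on the free group $F(S)$ by permuting the
generators. In $F(S)\rtimes A$ we write $w^b:=b^{-1}wb$.

\begin{lemma}\label{lemsemi}
Let $B\subset F(S)\rtimes A$ and $S_0\subset S$. Suppose that every element of
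$B$ has the form $wb$, with $b\in A$, $|w|\le L$ and $w,w^b\in F(S_0)$. Let
$\vartheta:S\to\bar S$ be an $A$-equivariant map that is injective on $S_0$.
Then the induced homomorphism $\phi:F(S)\rtimes A\to F(\bar S)\rtimes A$ is
$(B,L+1)$-tame.
\end{lemma}

\begin{proof}
For $x=af$, with $a\in A$ and $f\in F(\bar S)$ reduced, put
$$O(x):=\bigl\{pa^{-1}:p\in F(S_0),\ |p|\le L,\
\vartheta(p)^{-1}\text{ is a suffix of }f\bigr\}.$$
On $F(S_0)$ the map $\vartheta$ is injective and preserves length. So
$|O(x)|\le L+1$.

Let $u=wb\in B$. Then $x\phi(u)=ab\,(f\vartheta(w))^b$. Split the reduced word
$w$ as $pq^{-1}$, where $\vartheta(p)$ is the part of $\vartheta(w)$ that cancels
in $f\vartheta(w)$. Then $\vartheta(p)^{-1}$ is a suffix of $f$, and
$\vartheta(q^b)^{-1}$ is a suffix of $(f\vartheta(w))^b$. Hence
$pa^{-1}\in O(x)$ and $q^b(ab)^{-1}\in O(x\phi(u))$. Finally,
$u\,q^b(ab)^{-1}=wqa^{-1}=pa^{-1}$.
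\end{proof}

\begin{proposition}\label{prraag}
Let $G$ be a finitely generated right-angled Artin group,
$\psi:\Gamma\to G\wr\Sym(n)$ be a homomorphism, $T$ be a positive element and
$\ep>0$. Then there is $N\in\cW$ such that
$$\|T\|_{P\cap N}\le(1+\ep)\|T\|_{P\cap\ker\psi}
\quad\text{for every normal subgroup }P.$$
\end{proposition}

\begin{proof}
We use induction on the number of standard generators of $G$. If $G$ is trivial,
take $N:=\ker\psi$.

Otherwise fix a generator $v$. Let $A$ be generated by the other generators, and
$H$ by those among them that commute with $v$. Comparing presentations, we find
that $G=F(S)\rtimes A$ with $S=H\backslash A$. The subgroup $H$ is a retract of
the residually finite group $A$, so it is separable. Therefore every finite
subset of $S$ injects into a finite $A$-equivariant quotient of $S$.

Choose a finite set $B\subset G$ with $\psi(\supp T)\subset\widehat B$, and an
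integer $L$ that bounds the lengths of the $F(S)$-parts of its elements. The
corresponding bound for $B^m$ is $mL$. Fix $m$ with
$(mL+1)^{n/m}\le\sqrt{1+\ep}$. Lemma \ref{lemsemi} gives a $(B^m,mL+1)$-tame
homomorphism $\phi:G\to F(\bar S)\rtimes A$ with $\bar S$ finite.

The target of $\phi$ embeds in
$\bigl(F(\bar S)\rtimes\Sym(\bar S)\bigr)\times A$, and the first factor lies in
$\cC$. Hence $\ker\widehat\phi\psi=N'\cap\ker\psi'$ for some $N'\in\cW$ and some
homomorphism $\psi':\Gamma\to A\wr\Sym(n)$. By the induction hypothesis and
Corollary \ref{corpow}, there is $N''\in\cW$ such that for every $P$,
$$\|T\|_{P\cap N'\cap N''}\le\sqrt{1+\ep}\,\|T\|_{P\cap N'\cap\ker\psi'}
\le(1+\ep)\|T\|_{P\cap\ker\psi}.$$
Take $N:=N'\cap N''$.
\end{proof}

\subsection{Chains and genericity}

\begin{proposition}\label{prchain}
Let $N\in\cW_P$, $\cU$ be a neighborhood of $N$ in $\cN(P)$, $T$ be a positive
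element and $\ep\in(0,1)$. Put $N_{-1}:=P$. Then there are
$N_0,\dots,N_k\in\cW_P\cap\cU$ such that
$$\|T\|_{N_{j-1}}\le(1+\ep)\|T\|_{N_j}\ \text{ for }0\le j\le k,
\qquad\|T\|_{N_k}\le(1+\ep)\|T\|_N.$$
\end{proposition}

\begin{proof}
Write $N=P\cap\ker\psi$ with $\psi:\Gamma\to W\wr\Sym(n)$. Choose a finite set
$D\subset\Gamma$ such that $\cU$ contains every member of $\cN(P)$ that agrees
with $N$ on $D$. By residual finiteness, some normal subgroup
$\Gamma_0\supset\ker\psi$ of finite index agrees with $\ker\psi$ on $D$. Put
$N_0:=P\cap\Gamma_0$. Every normal subgroup between $N$ and $N_0$ lies in $\cU$.
Every subset of a finite group is $0$-small, so $\|T\|_P\le\|T\|_{N_0}$ by Lemma
\ref{lemsmall}.

Fix an integer $R\ge1$ with $\psi(\supp T)\subset\widehat{B_R}$. Apply
Proposition \ref{prmain} with $\ep/(2nR)$ in place of $\ep$ and with $L=mR$,
where $m$ is large and
$$e^{Cn\sqrt{mR}/m}\le1+\ep.$$
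For $1\le j\le k$ put $N_j:=N_{j-1}\cap\ker\widehat\phi_j\psi$. These subgroups
belong to $\cW_P$ and lie between $N$ and $N_0$.

By the triangle inequality and Lemma \ref{lemwr}, the set
$\widehat\phi_j\psi(\supp T)$ is $\frac\ep2$-small. Since
$(1-\frac\ep2)^{-1}\le1+\ep$, Lemma \ref{lemsmall} gives the first inequality.
Finally, $N_k=N_0\cap\ker\widehat\phi\psi$ and $N=N_0\cap\ker\psi$. So the
second inequality follows from Corollary \ref{corpow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thkey}]
The norms of a fixed positive element are bounded, and the functions $g$ of
Definition \ref{defspec} are uniformly continuous on bounded sets. Hence for
every $\beta>0$ there are a positive element $T$ and $\ep\in(0,1)$ such that,
for all $N,N'\in\cN(P)$,
\begin{equation}\label{eqtransfer}
\|T\|_{N'}\le(1+\ep)\|T\|_N\ \Longrightarrow\ \Theta(N')\le\Theta(N)+\beta.
\end{equation}
Let $\cK$ be the closure of
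$$\cK_0:=\{N\in\cW_P:\Theta(N)<\alpha\}.$$
By Lemma \ref{lemlsc}, $\Theta\le\alpha$ on $\cK$.

We show that $1\in\cK$. The group $\Gamma$ embeds in $G\wr\Sym(n)$ for a
right-angled Artin group $G$. In particular it is residually finite. Given a
finite set $D\subset\Gamma\setminus\{1\}$, choose a normal subgroup $\Gamma_0$
of finite index that misses $D$. Take $T,\ep$ as in \eqref{eqtransfer} for some
$\beta<\alpha-\Theta(1)$, and let $N$ be given by Proposition \ref{prraag} for
the embedding. Then $P\cap\Gamma_0\cap N$ lies in $\cK_0$ and misses $D$. Thus
$1\in\cK$.

Now let $N\in\cK_0$, let $\cU$ be a neighborhood of $N$ and let
$0<\beta<\alpha-\Theta(N)$. Proposition \ref{prchain} and \eqref{eqtransfer}
give $N_0,\dots,N_k\in\cW_P\cap\cU$ with
$$\Theta(N_{-1})\ge\alpha,\qquad\Theta(N_j)\ge\Theta(N_{j-1})-\beta,
\qquad\Theta(N_k)<\alpha.$$
For the least $j$ with $\Theta(N_j)<\alpha$, we have $N_j\in\cK_0\cap\cU$ and
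$\Theta(N_j)\ge\alpha-\beta$. As $\beta$ is arbitrarily small, each set
$\{N\in\cK:\Theta(N)>\alpha-1/i\}$ is dense in $\cK$. These sets are open by
Lemma \ref{lemlsc}. So their intersection $\{N\in\cK:\Theta(N)=\alpha\}$ is
residual.

This intersection and $\cK_0$ are disjoint dense subsets of $\cK$. Hence $\cK$
has no isolated points, and it is a Cantor set.
\end{proof}

\section{Bottoms of Spectra and Critical Exponents}\label{secgeo}

\subsection{A criterion for noncompact manifolds}
The subgroup $P$ now serves to control the part of $M$ outside a compact set.

\begin{proposition}\label{prcrit}
Suppose that $\Gamma=\pi_1(M)$ is virtually special. Let $P$ be a normal
subgroup, $K\subset M$ be compact and $U$ be the preimage of $M\setminus K$ in
$M_P$. Suppose that
$$\lambda_0(M_P)<\lambda<\lambda':=\min\bigl\{\lambda_0(U),\lambda_0(\tM)\bigr\}.$$
Then for every finite set $D\subset\Gamma\setminus\{1\}$ there are continuum
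many $N\in\cN(P)$ with $N\cap D=\emptyset$ and $\lambda_0(M_N)=\lambda$.
\end{proposition}

\begin{proof}
\emph{Step 1: a compactly supported potential.}
Choose smooth functions $\chi_0,\chi_1$ on $M$ such that $\chi_0^2+\chi_1^2=1$,
$\chi_0$ has compact support, and $\chi_1\ge0$ vanishes near $K$. Choose
$0\le v\in C_c^\infty(M)$ with
$$V:=v^2\ge\lambda'\chi_0^2+|\nabla\chi_0|^2+|\nabla\chi_1|^2.$$
Let $N\in\cN(P)$ and $f\in C_c^\infty(M_N)$. By \eqref{eqmono},
$\int|\nabla(\chi_1f)|^2\ge\lambda'\int\chi_1^2f^2$. We also have
$$\int|\nabla f|^2=\sum_{i=0,1}
\Bigl(\int|\nabla(\chi_if)|^2-\int|\nabla\chi_i|^2f^2\Bigr).$$
It follows that $\int|\nabla f|^2+\int Vf^2\ge\lambda'\int f^2$. So the operator
$H_N:=\Delta+V-\lambda$ on $M_N$ satisfies $H_N\ge c$, where
$c:=\lambda'-\lambda>0$.

\emph{Step 2: the Birman--Schwinger principle.}
Put
$$\Theta(N):=\|vH_N^{-1}v\|
=\sup_{0\ne f\in C_c^\infty(M_N)}\frac{\int Vf^2}{\langle H_Nf,f\rangle}.$$
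Recall that $\Delta-\lambda=H_N-V$. If $\Theta(N)>1$, then
$\lambda_0(M_N)<\lambda$. If $\Theta(N)\le1$, then
$\lambda_0(M_N)\ge\lambda+c(1-\Theta(N))$. If $\Theta(N)=1$, then there are
$f_i$ with $\langle H_Nf_i,f_i\rangle=1$ and $\int Vf_i^2\to1$. As $V$ is
bounded, the norms $\|f_i\|$ stay away from $0$, and so
$\lambda_0(M_N)\le\lambda$. Thus $\lambda_0(M_N)-\lambda$ has the same sign as
$1-\Theta(N)$, and they vanish together. In particular,
$$\Theta(1)<1<\Theta(P).$$

\emph{Step 3: $\Theta$ is spectral.}
For $0<a<b$ put $J_N:=\int_a^bve^{-tH_N}v\,dt$. Since $H_N\ge c$,
\begin{equation}\label{eqtime}
\bigl\|vH_N^{-1}v-J_N\bigr\|\le\|V\|_\infty\bigl(a+c^{-1}e^{-cb}\bigr)
\quad\text{for every }N\in\cN(P).
\end{equation}
Let $\Omega\subset\tM$ be a relatively compact Borel set that projects
bijectively onto $\supp v$. Identify the $L^2$-space of the preimage of
$\supp v$ in $M_N$ with $\ell^2(\Gamma/N;L^2(\Omega))$, by
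$\xi(x)(w):=f(xw)$. By \eqref{eqheat}, $J_N$ acts on this space by
$(J_N\xi)(x)=\sum_{\gamma\in\Gamma}T_\gamma\xi(x\gamma)$, where $T_\gamma$ has
the kernel
$$v(w)\,v(w')\int_a^be^{\lambda t}k_t(w,\gamma w')\,dt,\qquad w,w'\in\Omega.$$
These kernels are nonnegative and do not depend on $N$, and
$T_\gamma^*=T_{\gamma^{-1}}$.

The series $\sum_{\gamma\in\Gamma}k_t(w,\gamma w')$ has continuous nonnegative
terms. Its sum is the heat kernel on $M$, which is continuous. By Dini's theorem
it converges uniformly on $[a,b]\times\overline\Omega\times\overline\Omega$. Let
$E$ run through finite symmetric sets that exhaust $\Gamma$. By the Schur test,
the part of $J_N$ with $\gamma\notin E$ tends to $0$ in norm, uniformly in $N$.
The part with $\gamma\in E$ is given by a positive element. Together with
\eqref{eqtime}, this shows that $\Theta$ is spectral.

\emph{Step 4.} Apply Theorem \ref{thkey} with $\alpha=1$. The subgroups in $\cK$
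that miss $D$ form a nonempty open subset of $\cK$. A residual subset of a
Cantor set meets it in continuum many points.
\end{proof}

\subsection{Proof of Theorem \ref{thmain}}
By \eqref{eqmono}, $\cL(M)$ is contained in $[\lambda_0(M),\lambda_0(\tM)]$, and
it contains both endpoints. Let $\lambda_0(M)<\lambda<\lambda_0(\tM)$. We verify
the hypotheses of Proposition \ref{prcrit}.

Under condition \eqref{itspec}, take $P:=\Gamma$ and a compact set $K$ with
$\lambda_0(M\setminus K)>\lambda$. By Proposition \ref{prlist}, this case
includes all closed surfaces.

It remains to treat a noncompact surface $M$. Then $\Gamma$ is free, hence
virtually special, and it is nontrivial because $\lambda_0(M)<\lambda_0(\tM)$.
Choose $f\in C_c^\infty(M)$ with Rayleigh quotient less than $\lambda$. Choose a
compact connected smooth subsurface $K$ whose interior contains $\supp f$ and a
loop that is essential in $M$. After adding to $K$ the complementary components
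that are discs, we may assume that none of the closures $M_1,\dots,M_m$ of the
components of $M\setminus K$ is a disc.

Each boundary circle of $K$ is now $\pi_1$-injective on both sides. So $\Gamma$
is the fundamental group of a finite graph of groups with vertex groups
$\pi_1(K),\pi_1(M_1),\dots,\pi_1(M_m)$ and infinite cyclic edge groups. The
group $\pi_1(K)$ is free, hence residually torsion-free nilpotent by Magnus'
theorem. It therefore has a nilpotent quotient $A$ into which all edge groups
inject. Replacing $\pi_1(K)$ by $A$ gives a new graph of groups, whose
fundamental group is a quotient $\Gamma/P$. Its vertex groups embed in
$\Gamma/P$ \cite{Serre}.

Since $\pi_1(M_i)$ embeds in $\Gamma/P$, each component of $U$ is a universal
covering of the interior of some $M_i$. The same is true of each component of
the preimage of $M\setminus K$ in $\tM$. So the components of $U$ are isometric
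to open subsets of $\tM$, and
$$\lambda_0(U)\ge\lambda_0(\tM)>\lambda.$$

A component $K'$ of the preimage of $K$ in $M_P$ is a normal covering of $K$
with the amenable deck group $A$. Let $f'$ be the lift of $f$ to $K'$, and choose
$0\le\chi\in C_c^\infty(K')$ with $\sum_{a\in A}\chi\circ a^{-1}=1$. As $E$ runs
through a F\o lner sequence in $A$, the Rayleigh quotient of
$f'\sum_{a\in E}\chi\circ a^{-1}$ tends to that of $f$. Indeed, the cutoff equals
$1$ on $(1-o(1))|E|$ fundamental domains and vanishes on all but $o(|E|)$ of the
others, where it has uniformly bounded gradient (cf. \cite{Br81}). Hence
$\lambda_0(M_P)<\lambda$, and Proposition \ref{prcrit} applies. \qed

\subsection{Critical exponents}
Let $\Gamma$ act on a space $Z$ as in Theorem \ref{thexp}. Fix $o\in Z$ and put
$|\gamma|:=d(o,\gamma o)$ and $\delta:=\delta(\Gamma)>0$. Below, $C$ denotes
constants that depend only on the action. By Coornaert's theorem \cite{Coo},
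\begin{equation}\label{eqcoo}
C^{-1}e^{\delta R}\le\bigl|\{\gamma:|\gamma|\le R\}\bigr|\le Ce^{\delta R}
\quad\text{for all }R\ge0.
\end{equation}
The next lemma is a coarse form of Grigorchuk's cogrowth formula. Related
estimates appear in \cite{CDS}.

\begin{lemma}\label{lemexp}
The function $\Theta(N):=\max\{\delta(N),\delta/2\}$ is spectral on
$\cN(\Gamma)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a point and let $T=T^{(R)}$ be the indicator function of
$\{|\gamma|\le R\}$. Choose $D$ such that every point of $Z$ is within $D$ of
$\Gamma o$, and let $R>2D$.

Subdividing a geodesic shows that every $\gamma$ with $|\gamma|\le m(R-2D)$ is a
product of $m$ elements of $\supp T$. Hence
$$\bigl|\{\gamma\in N:|\gamma|\le m(R-2D)\}\bigr|
\le\sum_{\gamma\in N}(T^m)_\gamma\le\|T\|_N^m.$$
This gives $\ln\|T\|_N\ge(R-2D)\delta(N)$. Applying $T$ to the indicator
function of one coset and using \eqref{eqcoo}, we also get
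$\|T\|_N\ge C^{-1}e^{\delta R/2}$.

For the upper bound, let $\Theta(N)<s\le\delta+1$ and $\gamma\in\Gamma$. For
integers $0\le j\le i\le R$, consider the elements $\beta$ with
$|\beta|\in[i,i+1)$ and Gromov product
$(\gamma^{-1}o\,|\,\beta o)_o\in[j,j+1)$. They satisfy
$|\gamma\beta|\ge|\gamma|+i-2j-2$. By hyperbolicity, the points $\beta o$ lie
within $i-j+C$ of the point at distance $j$ from $o$ on a geodesic to
$\gamma^{-1}o$. By \eqref{eqcoo} and cocompactness, the number of such $\beta$
is at most $Ce^{\delta(i-j)}\le Ce^{2s(i-j)}$. Summing over $i$ and $j$, we get
$$\sum_{|\beta|\le R}e^{-s|\gamma\beta|}\le C(R+1)^2e^{sR}\,e^{-s|\gamma|}.$$
The function $u(x):=\sum_{\gamma\in x}e^{-s|\gamma|}$ on $\Gamma/N$ is positive,
and it is finite because $s>\delta(N)$. It satisfies $Tu\le C(R+1)^2e^{sR}u$. By
the Schur test, $\|T\|_N\le C(R+1)^2e^{sR}$. Now let $s\to\Theta(N)$.

Therefore $R^{-1}\ln\max\{\|T^{(R)}\|_N,1\}\to\Theta(N)$ as $R\to\infty$,
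uniformly in $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thexp}]
We have $\Theta(1)=\delta/2$ and $\Theta(\Gamma)=\delta$. By Theorem \ref{thkey}
and Lemma \ref{lemexp}, every $\alpha\in(\delta/2,\delta]$ equals $\delta(N)$
for some normal subgroup $N$, which must be infinite. Conversely, for actions of
this kind every infinite normal subgroup satisfies $\delta(N)>\delta/2$, by
\cite{AC,MYJ}.
\end{proof}

\section{Examples}\label{secex}

\begin{example}
Let $M$ be a closed hyperbolic surface and $\lambda\in(0,\frac14)$. Only
finitely many conjugacy classes are represented by closed geodesics of length at
most $R$. Let $D$ contain one element of each. Theorem \ref{thmain} gives
continuum many normal coverings with $\lambda_0=\lambda$ and systole greater
than $R$. So normal coverings of $M$ can converge locally to $\HH^2$ while
$\lambda_0$ stays equal to any prescribed number in $(0,\frac14)$.
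\end{example}

\begin{example}
Let $M$ be an infinite cyclic covering of a closed hyperbolic surface. Then
$\pi_1(M)$ is free of infinite rank and $\lambda_0(M)=\lambda_\infty(M)=0$. So
condition \eqref{itspec} of Theorem \ref{thmain} fails, and Proposition
\ref{prcrit} with $P=\Gamma$ gives nothing. Nevertheless
$\cL(M)=[0,\frac14]$. This is where the freedom to choose $P$ is used.
\end{example}

\begin{example}
Let $\Gamma$ be a non-elementary Fuchsian Schottky group with
$\delta(\Gamma)\le\frac12$. Every covering of $\Gamma\backslash\HH^2$ has
$\lambda_0=\frac14$. The critical exponents of the nontrivial normal subgroups
still fill $(\delta(\Gamma)/2,\delta(\Gamma)]$. So Theorem \ref{thexp} is not a
consequence of Theorem \ref{thmain}.
\end{example}

\begin{example}\label{exT}
Let $M$ be a closed quaternionic hyperbolic manifold of real dimension $4n\ge8$,
with sectional curvatures in $[-4,-1]$. Its fundamental group $\Gamma$ has
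property (T). Hence $0$ is an isolated point of $\cL(M)$, although
$\lambda_0(\tM)>0$. By Corlette's theorem \cite{Cor}, every subgroup of infinite
index has critical exponent at most $4n$, while $\delta(\Gamma)=4n+2$. So the
assumption that the group is virtually special cannot simply be removed from
Theorem \ref{thmain} \eqref{itspec} or from Theorem \ref{thexp}.
\end{example}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by
I. Agol, D. Groves and J. Manning), Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AC} G. Arzhantseva and C. Cashen, \emph{Cogrowth for group actions with
strongly contracting elements}, Ergodic Theory Dynam. Systems \textbf{40}
(2020), 1738--1754.

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-Manifold
Groups}, European Mathematical Society, 2015.

\bibitem{BMP} W. Ballmann, H. Matthiesen and P. Polymerakis, \emph{On the bottom
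of spectra under coverings}, Math. Z. \textbf{288} (2018), 1029--1036.

\bibitem{BE} L. Bartholdi and A. Erschler, \emph{Growth of permutational
extensions}, Invent. Math. \textbf{189} (2012), 431--455.

\bibitem{BJ} C. Bishop and P. Jones, \emph{Hausdorff dimension and Kleinian
groups}, Acta Math. \textbf{179} (1997), 1--39.

\bibitem{BMT} P. Bonfert-Taylor, K. Matsuzaki and E. Taylor, \emph{Large and
small covers of a hyperbolic manifold}, J. Geom. Anal. \textbf{22} (2012),
455--470.

\bibitem{BS} A. Broder and E. Shamir, \emph{On the second eigenvalue of random
regular graphs}, 28th Annual Symposium on Foundations of Computer Science, 1987,
286--294.

\bibitem{Br81} R. Brooks, \emph{The fundamental group and the spectrum of the
Laplacian}, Comment. Math. Helv. \textbf{56} (1981), 581--598.

\bibitem{Br85} R. Brooks, \emph{The bottom of the spectrum of a Riemannian
covering}, J. Reine Angew. Math. \textbf{357} (1985), 101--114.

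\bibitem{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord
d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. \textbf{159}
(1993), 241--270.

\bibitem{Cor} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent.
Math. \textbf{102} (1990), 521--541.

\bibitem{CDS} R. Coulon, F. Dal'Bo and A. Sambusetti, \emph{Growth gap in
hyperbolic groups and amenability}, Geom. Funct. Anal. \textbf{28} (2018),
1260--1320.

\bibitem{CLWY} R. Coulon, M. Louvaris, D. Wise and G. Yehuda, \emph{On the
growth spectrum of hyperbolic groups}, preprint.

\bibitem{DL} H. Donnelly and P. Li, \emph{Pure point spectrum and negative
curvature for noncompact manifolds}, Duke Math. J. \textbf{46} (1979), 497--503.

\bibitem{DS} R. Dougall and R. Sharp, \emph{Amenability, critical exponents of
subgroups and growth of closed geodesics}, Math. Ann. \textbf{365} (2016),
1359--1377.

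\bibitem{FS} K. Falk and B. Stratmann, \emph{Remarks on Hausdorff dimensions for
transient limit sets of Kleinian groups}, Tohoku Math. J. \textbf{56} (2004),
571--582.

\bibitem{FT} J. Frisch and O. Tamuz, \emph{Symbolic dynamics on amenable groups:
the entropy of generic shifts}, Ergodic Theory Dynam. Systems \textbf{37}
(2017), 1187--1210.

\bibitem{Gri} A. Grigor'yan, \emph{Heat Kernel and Analysis on Manifolds},
American Mathematical Society and International Press, 2009.

\bibitem{Haa} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra,
which has the metric approximation property}, Invent. Math. \textbf{50} (1979),
279--293.

\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct.
Anal. \textbf{17} (2008), 1551--1620.

\bibitem{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for
hyperbolic surfaces}, Ann. of Math. \textbf{198} (2023), 791--824.

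\bibitem{Jae} J. Jaerisch, \emph{A lower bound for the exponent of convergence
of normal subgroups of Kleinian groups}, J. Geom. Anal. \textbf{25} (2015),
298--305.

\bibitem{KP} M. Kassabov and I. Pak, \emph{Monotone parameters on Cayley graphs
of finitely generated groups}, preprint, 2024.

\bibitem{LP} P. Lax and R. Phillips, \emph{The asymptotic distribution of
lattice points in Euclidean and non-Euclidean spaces}, J. Funct. Anal.
\textbf{46} (1982), 280--350.

\bibitem{LM} L. Louder and M. Magee, \emph{Strongly convergent unitary
representations of limit groups} (with an appendix by W. Hide and M. Magee),
J. Funct. Anal. \textbf{288} (2025).

\bibitem{Mag} M. Magee, \emph{The limit points of the bass notes of arithmetic
hyperbolic surfaces}, preprint, 2024.

\bibitem{MYJ} K. Matsuzaki, Y. Yabuki and J. Jaerisch, \emph{Normalizer,
divergence type, and Patterson measure for discrete groups of the Gromov
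hyperbolic space}, Groups Geom. Dyn. \textbf{14} (2020), 369--411.

\bibitem{Osin} D. Osin, \emph{Weakly amenable groups}, Contemp. Math.
\textbf{298} (2002), 105--113.

\bibitem{Sap} M. Sapir, \emph{The rapid decay property and centroids in groups},
J. Topol. Anal. \textbf{7} (2015), 513--541.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Sul} D. Sullivan, \emph{Related aspects of positivity in Riemannian
geometry}, J. Differential Geom. \textbf{25} (1987), 327--351.

\bibitem{Sun} P. Sun, \emph{Ergodic measures of intermediate entropies for
dynamical systems with the approximate product property}, arXiv preprint, 2019.

\bibitem{TZ} O. Tamuz and T. Zheng, \emph{On the spectrum of asymptotic
entropies of random walks}, arXiv preprint, 2019.

\bibitem{Wise} D. Wise, \emph{The Structure of Groups with a Quasiconvex
Hierarchy}, Annals of Mathematics Studies \textbf{209}, Princeton University
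Press, 2021.

\end{thebibliography}

\end{document}
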